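# Critical percolation and sharp thresholds under a weak isoperimetric inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bond percolation on bounded-degree graphs in which $|\partial A|\ge\kappa|A|^\alpha$ for some $\alpha>0$, with no symmetry assumption. We prove a finite-size criterion for percolation that involves no sprinkling. It follows that on every infinite graph of this kind, uniform percolation fails at its own critical point. For finite graphs we obtain uniqueness, concentration and a sharp threshold for the giant component under a local hypothesis that cannot be dropped. The main tool is a new correlation inequality for four sets of vertices, valid on every finite graph.

## 1. Introduction

Two basic questions about the percolation transition are whether the large component appears abruptly and whether it is already present at the critical point. Most known answers use symmetry. This paper shows that an isoperimetric inequality, with any positive exponent, can take its place.

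Let $G=(V,E)$ be a connected graph, finite or infinite. Under $\mathbb P_p$ each edge is open with probability $p$, independently of the others. Write $\partial A$ for the edge boundary of $A\subset V$, $C(A)$ for the set of vertices joined to $A$ by open paths, and $B(v,r)$ for the ball of radius $r$ around $v$. For $\alpha\in(0,1]$, $\kappa>0$ and $d\ge2$, call $G$ an *$(\alpha,\kappa,d)$-graph* if its degrees are at most $d$ and
$$|\partial A|\ge\kappa|A|^\alpha\qquad\text{for every finite }A\text{ with }|A|\le|V|/2 .$$
Expanders correspond to $\alpha=1$, and $\alpha>0$ means that the isoperimetric dimension exceeds one. If $|V|=n$, let $L_1\ge L_2$ be the sizes of the two largest open components, and define $p_n^*(c)$ by $\mathbb P_{p_n^*(c)}(L_1\ge cn)=1/2$. The threshold at $c$ is *sharp* if, for each $\varepsilon>0$, the probability of $\{L_1\ge cn\}$ tends to $1$ at $p_n^*(c)+\varepsilon$ and to $0$ at $p_n^*(c)-\varepsilon$.

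Alon, Benjamini and Stacey (2004) proved that an expander has at most one giant component. The next result builds on theirs.

**Theorem 1.1** [Benjamini, Boucheron, Lugosi and Rossignol (2012)]. *For a sequence of $(1,\kappa,d)$-graphs, the threshold at every $c\in(0,1)$ is sharp.*

These authors asked what happens for $\alpha<1$. On infinite graphs, the corresponding questions go back to Benjamini and Schramm (1996). That $\alpha>0$ implies $p_c<1$ was proved recently; see Hartarsky, Severo and Teixeira (2026) for the history and a weighted version. That result concerns $p$ close to $1$. The results at the critical point assume symmetry. Hutchcroft (2016) excluded critical percolation on quasi-transitive graphs of exponential growth. The case of $\mathbb Z^d$ follows from an inequality conjectured by Kozma and Nitzan (2024) and proved in 2026. OpenAI (2026b) then treated all quasi-transitive graphs with $p_c<1$.

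Without symmetry the statement needs care, because some nonamenable trees of bounded degree percolate at $p_c$ [Lyons (1990)]. Following Schonmann (1999), we say that there is *uniform percolation* at $p$ if
$$\lim_{r\to\infty}\ \inf_{v\in V}\ \mathbb P_p\big(B(v,r)\leftrightarrow\infty\big)=1 .$$
On a quasi-transitive graph this is the same as the existence of an infinite cluster. Our main result is the following.

**Theorem 1.2.** *For every infinite $(\alpha,\kappa,d)$-graph there is $p_*\in(0,1)$ such that uniform percolation occurs at $p$ if and only if $p>p_*$. In particular, it does not occur at $p_*$.*

We deduce it from a finite-size criterion whose hypothesis and conclusion concern the same value of $p$.

**Theorem 1.3.** *For every $\alpha\in(0,1]$ there are $\delta,\gamma>0$ with the following property. Given $\kappa,d,r$ and $p_0>0$, there are $k,c,C>0$ such that, if $G$ is an infinite $(\alpha,\kappa,d)$-graph, $p\ge p_0$ and*
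$$\mathbb P_p\big(|C(B(v,r))|\ge k\big)\ge1-\delta\qquad\text{for all }v\in V,\tag{1}$$
*then for every finite $S\subset V$, every $v\in V$ and every $t\ge1$,*
$$\mathbb P_p(S\nleftrightarrow\infty)\le Ce^{-c|S|^\gamma},\qquad \mathbb P_p(t\le|C(v)|<\infty)\le Ce^{-c(\log t)^\gamma}.$$

For finite graphs, Theorem 1.1 fails for every $\alpha<1$ (Proposition 6.4). In the counterexample, a locally subcritical region separates two supercritical ones. Once such regions are excluded, every $\alpha>0$ suffices.

**Theorem 1.4.** *Let $G_n$ be $(\alpha,\kappa,d)$-graphs with $n$ vertices, and let $p_0\in(0,1)$ satisfy*
$$\lim_{r\to\infty}\ \inf_{k}\ \liminf_{n\to\infty}\ \min_{v}\ \mathbb P_{p_0}\big(|C(B(v,r))|\ge k\big)=1.\tag{2}$$
*Then there is $p_1<p_0$ such that, uniformly over $p\ge p_1$, the ratio $\mathbb E_pL_1/n$ is bounded away from zero and*
$$\mathbb E_p|L_1-\mathbb E_pL_1|+\mathbb E_pL_2=o(n).$$
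*The threshold at $c\in(0,1)$ is sharp whenever $p_n^*(c)\ge p_0$ for all large $n$.*

The rough plan is as follows. Condition (1) says that every ball is likely to meet a sparse random set, called the ghost field. We halve the density of this set repeatedly. The Kozma–Nitzan inequality controls each halving, provided that sets of logarithmic size reach the ghost with very high probability. The heart of the proof is therefore an error-correction statement: if all balls of a fixed radius reach a target with probability close to one, then a set $S$ fails to reach it with probability at most $Ce^{-c|S|^\gamma}$.

To prove this, we condition on failure. The interface between the two sides may fluctuate widely, but we show that it can be pinned down at small cost. Once it is pinned, the two sides touch in too many places for the cost to be small. The pinning rests on the following inequality. For four sets of vertices, write $\mathbb P(AB\,|\,CD)$ for the probability that no open path joins $A\cup B$ to $C\cup D$. Then
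$$\mathbb P(AB|CD)\,\mathbb P(AC|BD)\,\mathbb P(AD|BC)\le\mathbb P(A|BCD)\,\mathbb P(B|ACD)\,\mathbb P(C|ABD)\,\mathbb P(D|ABC).\tag{3}$$
After taking logarithms, (3) has the form of the *monogamy of mutual information*, which Hayden, Headrick and Maloney (2013) proved for minimal surfaces. We have not found it in the percolation literature. Gladkov (2024) proves other inequalities for connection probabilities on general graphs.

A quasi-transitive graph with $p_c<1$ is a $(1/2,\kappa,d)$-graph for some $\kappa$ and $d$ [see Lyons and Peres (2016)]. Theorem 1.2 therefore contains the theorem of OpenAI (2026b) and, unlike the proof given there, does not separate cases according to volume growth. That proof also brings two clusters together by shortening a path, but with different tools. Other close results, all for transitive graphs, are the locality theorems of Easo and Hutchcroft (2023) and Easo (2024), and the supercritical sharpness theorem of Diskin et al. (2026). Their proofs use sprinkling. Our use of fully open "seeds" comes from Grimmett and Marstrand (1990) and Kozma and Nitzan (2024).

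Section 2 fixes notation and states the inequalities we quote. Section 3 proves (3). Section 4 contains the pinning estimate and Section 5 the error-correction statement. Theorems 1.2–1.4 are proved in Section 6.

One question we leave open is whether Theorem 1.2 remains true when uniform percolation is replaced by the condition $\inf_v\mathbb P_p(v\leftrightarrow\infty)>0$.

## 2. Notation

A *network* is a finite multigraph whose edges are open independently, with probabilities $p_e\in[0,1]$. An edge of *weight* $w$ is open with probability $1-e^{-w}$. Let $D(X,Y)$ be the event that no open path joins $X$ to $Y$, and let $D(X,Y,Z)$ be the event that this holds for all three pairs. Write $Q(\cdot)=\mathbb P(D(\cdot))$ and
$$F(X,Y)=-\log Q(X,Y).$$
The quantity $F$ increases when $X$ or $Y$ is enlarged, and when edges are added or made more likely to be open.

A *pair* $(A,B)$ consists of nonempty sets with $Q(A,B)>0$. For a given pair, let $\nu=\mathbb P(\,\cdot\mid D(A,B))$. For a vertex or a set $m$, put
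$$a(m)=\nu(m\leftrightarrow A),\qquad b(m)=\nu(m\leftrightarrow B).$$
Thus $Q(A\cup m,B)=(1-b(m))\,Q(A,B)$, and $a(t)+b(t)\le1$ for a single vertex $t$.

Besides Harris's inequality, we quote two results.

**(BHK)** [van den Berg, Häggström and Kahn (2006)]. *Let $\mathcal C_A$ and $\mathcal C_B$ be the sets of open edges connected to $A$ and to $B$. Under $\nu$, two increasing functions of $\mathcal C_A$ are positively correlated. An increasing function of $\mathcal C_A$ and an increasing function of $\mathcal C_B$ are negatively correlated.*

In particular, enlarging $A$ can only decrease $b(t)$.

**(KN)** *In any network, for vertices $s,y$ and a nonempty set $Z$,*
$$\mathbb P(s\leftrightarrow y)\ge\mathbb P(s\leftrightarrow Z)\min_{z\in Z}\mathbb P(z\leftrightarrow y).$$

This is Conjecture 1 of Kozma and Nitzan (2024). It was proved in Leder (2026) and OpenAI (2026a); see Blanc-Renaudie (2026) and Theorem 1 of Gouéré (2026).

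To *tie* a vertex to $A$ with weight $w$ is to add an edge of weight $w$ from it to a vertex of $A$. If every vertex of a set $R$ is tied to $A$ with weight $w$, then $F(A,B)$ becomes
$$g(w)=-\log\mathbb E\big[e^{-w|C(B)\cap R|};\,D(A,B)\big].$$
This function is concave, and $g'(w)=\sum_{t\in R}b_w(t)$, where $b_w$ is computed in the new network. Hence
$$w\sum_{t\in R}b_w(t)\le g(w)\le g(0)+w\sum_{t\in R}b_0(t).\tag{4}$$

## 3. Disconnection probabilities are monogamous

Throughout this section we may assume, by continuity, that all $p_e<1$. We often write unions by juxtaposition.

**Theorem 3.1.** *Inequality (3) holds for any four disjoint nonempty sets of vertices in any network.*

The proof reveals an edge at one of the four sets. One factor in (3) is linear in the probability of this edge, and a suitable ratio of the other six turns out to be convex. The convexity comes from the next lemma, which is due to Kozma and Nitzan (2024).

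**Lemma 3.2.** *For disjoint nonempty sets $X,Y,Z$ and a vertex $t$,*
$$\mathbb P(t\leftrightarrow X\mid D(X,YZ))+\mathbb P(t\leftrightarrow Y\mid D(Y,XZ))\le\mathbb P(t\leftrightarrow XY\mid D(XY,Z)).$$

*Proof.* Apply (BHK) to the pair $(X,YZ)$. The event $D(Y,Z)$ is decreasing in $\mathcal C_{YZ}$, so the first term is at most $\mathbb P(t\leftrightarrow X\mid D(X,Y,Z))$. The second term is bounded in the same way. The two bounds add up to $\mathbb P(t\leftrightarrow XY\mid D(X,Y,Z))$. By (BHK) for the pair $(XY,Z)$, this is at most the right-hand side. ∎

*Proof of Theorem 3.1.* Contract the four sets to vertices $T_1,T_2,T_3,U$, called terminals. With $\{i,j,k\}=\{1,2,3\}$, the claim is
$$\Pi:=\prod_{i=1}^3\frac{Q(T_iU,\,T_jT_k)}{Q(T_i,\,T_jT_kU)}\le Q(U,T_1T_2T_3).\tag{5}$$
We use induction on the number of edges having a nonterminal endpoint. An edge $e$ between two terminals multiplies both sides of (3) by $(1-p_e)^2$, so we may delete all such edges, and all loops. If $U$ is then isolated, both sides of (5) equal $1$.

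Otherwise, choose an edge $e=Ut$ and regard both sides as functions of $s=p_e\in[0,1]$. The values $s=0$ and $s=1$ correspond to deleting and contracting $e$, so (5) holds there by induction. The right-hand side is affine in $s$. It therefore suffices to show that $\Pi$ is convex.

In the network with $e$ deleted, set
$$u_i=\mathbb P(t\leftrightarrow T_i\mid D(T_i,T_jT_kU)),\qquad \bar u_i=\mathbb P(t\leftrightarrow T_jT_k\mid D(T_jT_k,T_iU)).$$
Then
$$\Pi(s)=\Pi(0)\prod_{i=1}^3\frac{1-s\bar u_i}{1-su_i},$$
and $\bar u_i\ge u_j+u_k$ by Lemma 3.2. Put $x_i=u_i/(1-su_i)$, $\bar x_i=\bar u_i/(1-s\bar u_i)$ and $\sigma=x_1+x_2+x_3$. The function $u\mapsto u/(1-su)$ is increasing and superadditive, so $\bar x_i=\sigma-x_i+e_i$ with $e_i\ge0$. Differentiating twice gives
$$\frac{\Pi''}{\Pi}=\Big(\sum\bar x_i-\sum x_i\Big)^2+\sum x_i^2-\sum\bar x_i^2=2\sum e_ix_i+\Big(\sum e_i\Big)^2-\sum e_i^2\ge0.\qquad∎$$

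We use Theorem 3.1 through the following consequence. When well-connected vertices are added to one side of a pair, their marginal costs sum to a small fraction of the total cost.

**Lemma 3.3.** *Let $T$ be disjoint from $A\cup B$, and suppose that $F(t,A\cup B)\ge\Lambda>0$ for each $t\in T$. Put $A_t=A\cup T\setminus\{t\}$. If $(A\cup T,B)$ is a pair, then*
$$\sum_{t\in T}\mathbb P\big(t\leftrightarrow B\mid D(A_t,B)\big)\le\frac2\Lambda F(A\cup T,B).$$

*Proof.* Let $S(X)=F(X,(A\cup B\cup T)\setminus X)$. For nonempty $X\subset T$, define
$$I(X)=S(B)+S(X)-S(BX).$$
Let $X,X'\subset T$ be disjoint. Theorem 3.1, applied to $B$, $X$, $X'$ and the rest of $A\cup T$, says that $I(XX')\ge I(X)+I(X')$. Harris's inequality gives $S(T)\le S(B)+S(BT)$. Therefore
$$\sum_{t\in T}I(t)\le I(T)\le2S(B)=2F(A\cup T,B).$$

Fix $t\in T$. Let $a=a(t)$ and $b=b(t)$ refer to the pair $(A_t,B)$, and let $q=Q(t,A_t\cup B)\le e^{-\Lambda}$. By Harris's inequality, $1-a-b\ge q$. Thus
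$$e^{I(t)}=\frac{1-a}{(1-b)\,q}\ge1+be^\Lambda .$$
Since $b\le1$, concavity of the logarithm gives $I(t)\ge\Lambda b$. ∎

The same induction shows that conditioning on $D(A,B)$ cannot detach a well-connected set from both sides.

**Lemma 3.4.** *If $(A,B)$ is a pair and $F(m,A\cup B)\ge\Lambda$, then $\nu(m\nleftrightarrow A\cup B)\le2/\Lambda$. In particular, $a(m)+b(m)\ge1-2/\Lambda$.*

*Proof.* We may assume that $m$ misses $A\cup B$. Contract $A$, $B$ and $m$ to vertices $A,B,U$. In the contracted network, let $z=Q(A,B)$ and $x=Q(A,U,B)$. Contraction can only decrease $Q(A,B)$, so $\nu(m\nleftrightarrow A\cup B)\le x/z$. It suffices to prove that $\rho=z/x-1$ satisfies
$$e^{-2\rho}\le Q(U,AB).$$

We use induction on the number of edges. If $U$ is isolated, both sides equal $1$. Otherwise let $e=Ut$ be an edge that is not a loop, and let $s=p_e$ vary. The inequality holds at $s=0$ by induction. It holds at $s=1$ by induction if $t\notin\{A,B\}$, and because $\rho\to\infty$ as $s\to1$ if $t\in\{A,B\}$. It remains to check that $e^{-2\rho}$ is convex in $s$.

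Write $z(s)=z_0-sk$ and $x(s)=x_0-sj$. In the network with $e$ deleted,
$$j=\mathbb P(D(A,U,B),\ t\leftrightarrow AB),$$
and $k$ is the probability that $D(A,B)$ holds, with one of $U,t$ connected to $A$ and the other to $B$. By (BHK) for the pair $(AU,B)$,
$$\mathbb P(t\leftrightarrow B\mid D(A,B),\,U\leftrightarrow A)\le\mathbb P(t\leftrightarrow B\mid D(A,U,B))\le j/x_0 .$$
[This comparison is also used in OpenAI (2026b).] The same bound holds with $A$ and $B$ exchanged, so $k\le(z_0-x_0)j/x_0$. Consequently
$$\rho'=\frac{jz_0-kx_0}{x(s)^2}\ge\frac j{x(s)},\qquad \rho''=\frac{2j\rho'}{x(s)}\le2(\rho')^2 .$$
Hence $(e^{-2\rho})''=(4(\rho')^2-2\rho'')e^{-2\rho}\ge0$. ∎

## 4. Well-connected vertices can be assigned a side at small cost

Tying $n$ vertices to the two sides of a pair could increase $F$ by an amount of order $n$. We show that much less is needed when the vertices are well connected.

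**Proposition 4.1.** *For every $\varepsilon>0$ there is $\Lambda$ with the following property. Let $(A,B)$ be a pair and $n\ge1$. Let $W$ be a set of at most $n$ vertices, each satisfying $F(t,A\cup B)\ge\Lambda$. Then each vertex of $W$ can be tied to $A$ or to $B$ with weight $n$ so that, in the new network, $F$ is at most $3n^\varepsilon(F(A,B)+1)$.*

We first treat ties to one side.

**Lemma 4.2.** *Suppose that $F(t,A\cup B)\ge\Lambda$ and $b(t)\le4/5$ for all $t\in R$. Then, with $g$ as in Section 2, the function $g(w)\,w^{-10/\Lambda}$ is nonincreasing.*

*Proof.* Vertices of $R\cap A$ play no role, so we discard them. Let $T\subset R$ be the random set of vertices whose ties are open. Below, $Q$ and $F$ refer to the original network and $\mathbb E$ averages over $T$. Thus $e^{-g(w)}=\mathbb E\,Q(A\cup T,B)$.

Let $A_t=A\cup T\setminus\{t\}$ and $\beta_t=\mathbb P(t\leftrightarrow B\mid D(A_t,B))$. By (BHK), $\beta_t\le4/5$ for every $T$. If $t\leftrightarrow B$ and the two sides are disconnected, the tie at $t$ must be closed. Hence
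$$e^{-g(w)}b_w(t)=e^{-w}\,\mathbb E[Q(A_t,B)\beta_t].$$
It follows that
$$\mathbb E\big[\mathbf 1_{t\in T}\,Q(A\cup T,B)\,\beta_t\big]=(1-e^{-w})\,\mathbb E\big[Q(A_t,B)(1-\beta_t)\beta_t\big]\ge\frac w5\,e^{-g(w)}b_w(t).$$
Sum over $t\in R$. Lemma 3.3 and the concavity of $x\log(1/x)$ give
$$\frac w5\,e^{-g(w)}g'(w)\le\frac2\Lambda\,\mathbb E\big[Q(A\cup T,B)F(A\cup T,B)\big]\le\frac2\Lambda\,e^{-g(w)}g(w).$$
Thus $wg'(w)\le10g(w)/\Lambda$. ∎

*Proof of Proposition 4.1.* Let $H(w)$ be the least value of $F$ obtainable by tying each vertex of $W$ to one side with weight $w$. Fix $M\ge2$ with $2\log3/\log M\le\varepsilon$. We claim that, if $\Lambda$ is large enough in terms of $M$, then
$$H(Mw)\le3H(w)\qquad\text{for all }w>0.\tag{6}$$
Since $H$ is nondecreasing and $H(1/n)\le F(A,B)+1$, the proposition follows by applying (6) $\lceil2\log n/\log M\rceil$ times.

Start from an optimal system of ties of weight $w$, which we call the old ties, and write $H=H(w)$. We keep them while adding new ties of weight $Mw$. At every stage, (4) gives
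$$w\sum_{t\text{ with old tie to }A}b(t)\le F,\qquad w\sum_{t\text{ with old tie to }B}a(t)\le F,\tag{7}$$
where $a$, $b$ and $F$ refer to the current network. We may assume $\Lambda\ge4$, so that $\max(a(t),b(t))\ge1/4$ on $W$ by Lemma 3.4.

A *step* gives new ties to $A$ to a set $R\subset W$ on which currently $b\le a$, or does the same with the sides exchanged. On such a set $b\le1/2$, and (7) yields $w\sum_{t\in R}b(t)\le2F$. By (4), ties of weight $\eta w$ on $R$ multiply $F$ by at most $1+2\eta$. By Lemma 4.2, a full step therefore multiplies $F$ by at most
$$(1+2\eta)(M/\eta)^{10/\Lambda},\qquad 0<\eta<1.$$
We will make at most $2+\lceil\log_2(12M)\rceil$ steps. Choose $\eta$ small and then $\Lambda$ large, so that $F\le2H$ throughout.

In the first step, give new ties to $A$ to all vertices with $b\le a$. In the second, give new ties to $B$ to all remaining vertices that now have $a\le b$. A vertex still without a new tie had $b\ge1/4$ before the first step and $a\ge1/4$ after it. By (7), there are at most $4H/w+8H/w$ such vertices.

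Each further step can handle at least half of the remaining vertices, by choosing the side that the majority prefers. After $\lceil\log_2(12M)\rceil$ further steps, at most $H/(Mw)$ vertices remain. Tie these to $A$, which increases $F$ by at most $H$. Deleting the old ties now proves (6). ∎

## 5. Large sets are hard to disconnect

Let $G=(V,E)$ be a finite graph with degrees at most $d$, and let $B_0\subset V$ satisfy
$$|\partial X|\ge\kappa|X|^\alpha\qquad\text{for all }X\subset V\setminus B_0.\tag{8}$$
Edges of $G$ are open with probability $p\in[p_0,1)$. Add a *ghost vertex* $y$, joined to every vertex by an edge of weight $h\ge0$. Put $Y=B_0\cup\{y\}$ and $m_v=B(v,r)$. From now on, $c$ and $C$ denote positive constants depending only on $\alpha,\kappa,d,r,p_0$. They never depend on $h$.

**Proposition 5.1.** *There are $\Lambda$ and $\gamma\in(0,1)$, depending only on $\alpha$, with the following property. If $F(m_v,Y)\ge\Lambda$ for all $v\in V$, then*
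$$F(S,Y)\ge c|S|^\gamma-1\qquad\text{for all nonempty }S\subset V.$$

Here is the idea. If the conclusion fails, isoperimetry supplies many paths from one side of the interface to the other. We open a small random sample of balls along these paths, which barely changes $F$. We then assign the sampled balls to the two sides using Proposition 4.1. This also determines the side of most unsampled balls, so the paths can be shortened. After a bounded number of rounds they have length one, which is impossible.

**Lemma 5.2.** *Let $(A,B)$ be a pair. Let $v_1,\dots,v_n$ be independent random vertices whose laws have atoms at most $\omega$. Let $Q'$ be the probability of $D(A,B)$ after all edges inside the balls $B(v_i,r+1)$ are declared open. Then*
$$\mathbb E\big[1-Q'/Q(A,B)\big]\le Cn\sqrt{\omega\,(F(A,B)+1)}.$$

*Proof.* First let $n=1$, and allow some edges to have been declared open already. Write $Q=Q(A,B)$ and $F=F(A,B)$. Let $\mu$ be the law of $v_1$, and let $O_v$ be the event that all edges inside $B(v,r+1)$ are open. Set
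$$X=\sum_v\mu(v)\,\mathbf 1_{O_v}/\mathbb P(O_v).$$
Then $\mathbb EX=1$ and $\nu(X)=\mathbb EQ'/Q$. Changing one edge $e$ changes $X$ by at most some $c_e\le C\omega$, and $\sum_ec_e\le C$. Jensen's inequality and the bounded differences inequality give, for $\lambda>0$,
$$e^{\lambda(1-\nu(X))}\le e^{F}\,\mathbb Ee^{\lambda(1-X)}\le e^{F+C\lambda^2\omega}.$$
Optimizing over $\lambda$ yields
$$Q-\mathbb EQ'\le C\sqrt\omega\;Q\sqrt{1+\log(1/Q)}.$$
The right-hand side is increasing in $Q$. We may therefore open the $n$ balls one after another and add the bounds. ∎

We now fix the parameters. Let
$$J=\lceil24/\alpha\rceil+1,\qquad\gamma=\frac{\alpha}{48(J+1)},\qquad\varepsilon=\frac\gamma{4J}.$$
Choose $\Lambda\ge\max(40,20/\varepsilon)$ large enough for Proposition 4.1 with this $\varepsilon$. For the rest of the section, assume $F(m_v,Y)\ge\Lambda$ for all $v$.

A *state* is a pair $(A,B)$ with $Y\subset B$. By Lemma 3.4, in every state,
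$$a(m_v)+b(m_v)\ge0.95\qquad\text{for all }v.\tag{9}$$
For a large parameter $K$ and $0\le j\le J$, set $\tau_j=K^{-3\gamma(J+1-j)}$. Then $K^{-\alpha/16}\le\tau_j\le K^{-3\gamma}$.

**Lemma 5.3.** *Let $K$ exceed a sufficiently large constant, and let $0\le j<J$. Let $(A,B)$ be a state with $F(A,B)+1\le K^{2\gamma-\gamma/J}$. Let $\mu_+,\mu_0,\mu_-$ be probability measures on $V$ with atoms at most $K^{-3\alpha/4}$. Suppose that $a(m_v)\ge1/4$ on the support of $\mu_+$, and $a(m_v)\le\tau_j$ on the support of $\mu_-$.*

*Then there is a state $(A',B')$ with $F(A',B')+1\le K^{\gamma/J}(F(A,B)+1)$ in which, for $\tau=\tau_{j+1}$,*
$$\begin{aligned}\mu_+\{v:b(m_v)\ge\tau\}&\le K^{-\alpha/6},\\ \mu_0\{v:\min(a(m_v),b(m_v))\ge\tau\}&\le K^{-\alpha/6},\\ \mu_-\{v:a(m_v)\ge\tau\}&\le1/10.\end{aligned}\tag{10}$$
*The measure $\mu_-$ may be omitted from both hypothesis and conclusion.*

*Proof.* Write $Q=Q(A,B)$ and $F=F(A,B)$. Independently, sample $n=\lceil K^{\alpha/4}\rceil$ vertices from each of $\mu_+$ and $\mu_0$, and $n'=\lceil K^{-\gamma/2}/\tau_j\rceil\le n$ vertices from $\mu_-$.

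*Step 1: labelling the sample.* Let $B^-$ be the union of $B$ and the balls $m_v$ of the $\mu_-$-sample. A union bound gives
$$Q(A,B^-)\ge(1-n'\tau_j)Q\ge0.99\,Q .$$
Next declare open all edges inside the balls of radius $r+1$ around the other $2n$ sampled vertices. Let $D'$ be the event that $A$ and $B^-$ are disconnected after this modification. Then $D'\subset D(A,B)$. For the pair $(A,B^-)$, the bound in Lemma 5.2 is at most $CK^{-\alpha/8+\gamma}$, which tends to zero. So, with probability at least $3/4$ over the sample, $\mathbb P(D')\ge0.98\,Q$. Suppose this holds.

In the modified network, each of these $2n$ vertices $v$ is connected to all of $m_v$, so $F(v,A\cup B^-)\ge\Lambda$. If $v$ belongs to the $\mu_+$-sample, then
$$\mathbb P(m_v\leftrightarrow A,\ D')\ge(1/4-0.02)\,Q .$$
Hence $b(v)\le4/5$ for the pair $(A,B^-)$ in the modified network.

Tie the $\mu_+$-sample to $A$ with weight $n$. By (4) at weight $1/n$ and Lemma 4.2, the resulting cost is at most $n^{20/\Lambda}(F+2)$. Then tie the $\mu_0$-sample using Proposition 4.1. The final cost $F''$ satisfies
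$$F''\le9n^{2\varepsilon}(F+1)\le K^{2\gamma}.$$
The probability that some tie is closed is at most $2ne^{-n}\le e^{-F''}/2$.

Label each sampled ball $m_v$ by the side to which $v$ is tied, and label the $\mu_-$-balls by $B$. Let $\bar A$ and $\bar B$ be obtained by adding to $A$ and $B$ the balls with the corresponding label. If all ties are open and the two sides are disconnected, then $D(\bar A,\bar B)$ holds in the original configuration. Therefore, in the original network,
$$F(\bar A,\bar B)+1\le F''+2\le K^{\gamma/J}(F+1)\le K^{2\gamma}.$$

*Step 2: passing to unsampled balls.* We use the sample compression argument of Littlestone and Warmuth (1986). Start again from $(A,B)$. While some ball labelled $A$ has $b\ge\tau$ in the current state, or some ball labelled $B$ has $a\ge\tau$, add that ball to its side. Each addition raises the cost by at least $\tau$, and the cost never exceeds $F(\bar A,\bar B)$. The procedure thus stops after at most
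$$k=\lfloor K^{2\gamma}/\tau\rfloor=\lfloor K^{-\gamma}/\tau_j\rfloor\le K^{\alpha/16}$$
additions. In the final state $(A',B')$, no sampled vertex lies in the set appearing in (10) for its own measure.

There are at most $(6n+1)^k\le e^{Ck\log K}$ ways to choose at most $k$ indices of the sample together with their labels. Fix such a choice and condition on the chosen vertices. If they define a state violating (10), the probability that all other sampled vertices avoid the corresponding sets is at most
$$\max\Big(e^{-K^{-\alpha/6}(n-k)},\ e^{-(n'-k)/10}\Big).$$
Since $K^{-\alpha/6}n\ge K^{\alpha/12}$ and $n'\ge K^{\gamma/2}k$, the union bound over all choices tends to zero. Thus there is a sample for which Step 1 applies and $(A',B')$ satisfies (10). ∎

*Proof of Proposition 5.1.* The claim is trivial if $S$ meets $B_0$. Define the *size* of a state as the number of $v\in V\setminus B_0$ with $a(m_v)\ge1/4$. If $S$ misses $B_0$, the state $(S,Y)$ has size at least $|S|$.

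Among states of positive size, choose one minimizing $(F+1)/\text{size}^\gamma$, and let $F$ and $K$ be its cost and size. It suffices to bound this minimum below by a constant. We may therefore assume that $F+1\le K^\gamma$ and that $K$ is larger than any given constant. We will reach a contradiction by applying Lemma 5.3 for $j=0,\dots,J-1$.

Every state produced along the way has cost $F'$ with $F'+1\le K^\gamma(F+1)$. By minimality, its size is at most $K^2$.

By (8) and Menger's theorem, there are at least $\kappa K^\alpha$ edge-disjoint self-avoiding paths from the $K$ counted vertices to $B_0$. Each vertex lies on at most $d$ of them. Turn each path into a walk of exactly $K^3$ steps, by stopping it at time $K^3$ and letting it stand still once it reaches $B_0$. Later we also equalize the lengths of walks by letting them stand still at their endpoints.

In each round, choose one of the current walks uniformly. Let $\mu_+$ be the law of its first vertex, $\mu_0$ the law of its position at a uniform time, and $\mu_-$ the law of its last vertex. In round $j=0$, omit $\mu_-$. Each round will keep at least half of the walks, so all atoms are at most $2^Jd/(\kappa K^\alpha)\le K^{-3\alpha/4}$.

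After applying Lemma 5.3, call a time *ambiguous* for a walk if the ball at that time has $\min(a,b)\ge\tau_{j+1}$. By (10) and Markov's inequality, at least half of the walks satisfy the following conditions, and we keep only these:

- the first ball has $b<\tau_{j+1}$, and hence $a\ge0.9$ by (9);
- the proportion of ambiguous times is at most $10K^{-\alpha/6}$;
- if $j\ge1$, the last ball has $a<\tau_{j+1}$.

In round $j=0$, a kept walk spends at most $K^2$ times at vertices of $V\setminus B_0$ with $a(m_v)\ge1/4$. At all other times its ball has $b\ge0.7$, by (9) or because its centre lies in $B_0$. One of these other times is unambiguous, and then $a<\tau_1$. We end the walk there.

In a round $j\ge1$, let $\ell$ be the current length. At an unambiguous time, either $a\ge0.9$ or $a<\tau_{j+1}$. The first alternative holds at the start of a kept walk and the second at its end. So there is a subwalk from a ball with $a\ge0.9$ to a ball with $a<\tau_{j+1}$ whose interior times are all ambiguous. Its length is at most
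$$\lfloor20K^{-\alpha/6}\ell\rfloor+1\le\max(1,K^{-\alpha/8}\ell).$$
We replace the walk by this subwalk. In both cases the hypotheses of Lemma 5.3 hold for the next round.

Since $(J-1)\alpha/8\ge3$, after the last round each walk is a single step $uv$, with $a(m_u)\ge0.9$ and, by (9), $b(m_v)\ge0.9$. Opening the edges inside $B(u,r+1)$ then connects the two sides with $\nu$-probability at least $0.8$. But for a uniformly chosen walk, Lemma 5.2 with $n=1$ bounds the mean of this probability by $CK^{-3\alpha/8+\gamma}$. This is a contradiction for large $K$. ∎

## 6. The finite-size criterion and the threshold phenomenon

We keep the setting of Section 5 and put $\delta=e^{-2\Lambda}/4$. All three theorems follow from the next statement, in which there is no ghost.

**Proposition 6.1.** *There is $k$, depending only on $\alpha,\kappa,d,r,p_0$, with the following property. Suppose that (8) holds and that*
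$$\mathbb P_p\big(|C(m_v)|<k,\ m_v\nleftrightarrow B_0\big)\le\delta\qquad\text{for all }v\in V.$$
*Then for all $S\subset V$, $v\in V$ and $t\ge1$,*
$$\mathbb P_p(S\nleftrightarrow B_0)\le e^{1-c|S|^\gamma},\qquad\mathbb P_p\big(|C(v)|\ge t,\ v\nleftrightarrow B_0\big)\le Ce^{-c(\log t)^\gamma}.$$

Let $\psi_h(S)$ denote $Q(S,Y)$ when the ghost edges have weight $h$. With $C(S)$ computed in $G$,
$$\psi_h(S)=\mathbb E_p\big[e^{-h|C(S)|};\,S\nleftrightarrow B_0\big].$$
The Cauchy–Schwarz inequality gives $\psi_h(S)\le\psi_{2h}(S)^{1/2}$. The following lemma replaces this crude bound by a summable error.

**Lemma 6.2.** *If $0<h\le1/2$ and $\psi_h(m_v)\le e^{-\Lambda}$ for all $v$, then for every nonempty $S\subset V$,*
$$\psi_h(S)\le\psi_{2h}(S)+Ce^{-c(\log(1/h))^\gamma}.$$

*Proof.* We may assume that $S$ misses $B_0$. Work with ghost weight $h$, and let
$$R=\Big\lceil\frac{\log(1/h)}{4\log(2d/p_0)}\Big\rceil .$$
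Let $T_v$ consist of the first $R$ vertices of a shortest path from $v$ to $B_0$, or of the whole path if it is shorter. By Proposition 5.1, $Q(T_v,Y)\le e^{1-cR^\gamma}$.

For $0\le s\le h$, let $Z_s$ contain each vertex independently with probability $1-e^{-s}$. Let $\Psi(s)$ be the probability of $D(S,Y)$ after the paths $T_v$, $v\in Z_s$, are declared open. Then $\Psi(0)=\psi_h(S)$.

Given $Z_h$, apply (KN) with $S$ and $Y$ contracted and with intermediate set $Z_h\cup Y$. Averaging over $Z_h$ gives
$$\Psi(h)\le\psi_{2h}(S)+e^{1-cR^\gamma}.\tag{11}$$

It remains to compare $\Psi(0)$ with $\Psi(h)$. The derivative $-\Psi'(s)$ is the sum over $v$ of the probability that $D(S,Y)$ holds but is destroyed by also opening $T_v$. Condition on $Z_s$, and open the edges of $T_v$ one at a time. Just before the connection appears, some edge of $T_v$ is closed and pivotal. This modification costs a factor at most $p_0^{-R}$ in probability and has at most $2^R$ preimages. Each edge lies on at most $d^R$ of the paths. Hence
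$$-\Psi'(s)\le(2d/p_0)^R\,\mathbb E\sum_{e\in E}\mathbb P(e\text{ is closed and pivotal}\mid Z_s).$$

We bound the sum as in O'Donnell and Servedio (2007). Explore the cluster of $S$ one vertex at a time, testing first the ghost edge and then the other edges at that vertex, and stop on reaching $Y$. The expected number of edges of $G$ queried is at most $d/(1-e^{-h})\le2d/h$. Let $\xi_e$ be the indicator that $e$ is open, and sum only over edges not already declared open. Then
$$p\sum_e\mathbb P(e\text{ is closed and pivotal})=\mathbb E\Big[\mathbf 1_{S\leftrightarrow Y}\sum_{e\text{ queried}}(\xi_e-p)\Big]\le\sqrt{2d/h},$$
because the last sum is a stopped martingale. Therefore
$$\Psi(0)-\Psi(h)\le C(2d/p_0)^R\sqrt h\le Ch^{1/4}.$$
Together with (11), this proves the lemma. ∎

*Proof of Proposition 6.1.* Let $h_j=2^{-j}$. The error in Lemma 6.2 at $h_j$ is at most $\epsilon_j=Ce^{-cj^\gamma}$, which is summable. Choose $j_0$ with $\sum_{j>j_0}\epsilon_j\le e^{-2\Lambda}/2$, and then $k$ with $e^{-kh_{j_0}}\le\delta$. The hypothesis gives $\psi_{h_{j_0}}(m_v)\le e^{-2\Lambda}/2$ for all $v$.

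Suppose that $\psi_{h_j}(m_v)\le e^{-2\Lambda}$ for all $v$. Then $\psi_{h_{j+1}}(m_v)\le e^{-\Lambda}$, so Lemma 6.2 applies at $h_{j+1}$. By induction, for all $j\ge j_0$,
$$\psi_{h_j}(m_v)\le e^{-2\Lambda}/2+\sum_{j_0<i\le j}\epsilon_i\le e^{-2\Lambda}.$$
Let $j\to\infty$. Proposition 5.1 with $h=0$ then gives the first conclusion. For the second, sum Lemma 6.2 with $S=\{v\}$ to get, for $j\ge j_0$,
$$(1-e^{-1})\,\mathbb P_p\big(|C(v)|\ge2^j,\ v\nleftrightarrow B_0\big)\le\psi_0(v)-\psi_{h_j}(v)\le\sum_{i>j}\epsilon_i.\qquad∎$$

*Proof of Theorem 1.3.* The case $p=1$ is trivial. Let $U\subset V$ be finite and let $B_0$ be its set of outside neighbours. The graph induced on $U\cup B_0$ satisfies (8). Each of its balls of radius $r$ either meets $B_0$ or is a ball of $G$, so (1) implies the hypothesis of Proposition 6.1. Let $U$ increase to $V$. ∎

*Proof of Theorem 1.2.* The set of parameters with uniform percolation is an interval that contains $1$ and no $p<1/d$. Suppose it contains $p$. Choose $r$ such that $\mathbb P_p(B(v,r)\leftrightarrow\infty)\ge1-\delta/2$ for all $v$, and take $k$ from Theorem 1.3 with $p_0=p/2$.

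The event in (1) depends on at most $d^{r+k+2}$ edges. Its probability is therefore Lipschitz in the parameter, uniformly in $v$, and (1) holds at some $p'\in(p/2,p)$. Since $|B(v,R)|\ge R$ for every $R$, Theorem 1.3 gives uniform percolation at $p'$. So the interval has no smallest element. ∎

*Proof of Theorem 1.4.* For any set $B_0$ with $|B_0|\ge n^{1/3}$, condition (8) holds with exponent $\alpha/3$. Use the constants for this exponent, with $p_0/2$ as the lower bound on $p$. By (2) and the Lipschitz argument just given, there are $r$ and $p_2<p_0$ such that Proposition 6.1 applies for all large $n$, all $p\in[p_2,1)$ and all such $B_0$. Fix $p_1\in(p_2,p_0)$. The estimates below are uniform in $p$ and $v$, and are trivial at $p=1$.

Take $B_0$ to be a uniformly random set of size $\lceil n^{1/3}\rceil$. A given cluster of size less than $n^{1/3}$ meets it with probability $o(1)$. Proposition 6.1 then yields constants $\zeta_t\to0$ and $c_1>0$ such that, for $p\ge p_2$,
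$$\mathbb P_p(t\le|C(v)|<n^{1/3})\le\zeta_t+o(1),\qquad\mathbb P_p(|C(v)|\ge n^{1/3})\ge c_1-o(1).\tag{12}$$
For the second bound, take $S$ to be a ball of large constant radius around $v$ and apply Harris's inequality.

Next we show that large clusters merge. Use the monotone coupling, and fix $0<\eta\le p_1-p_2$ and $p\ge p_1$. Condition on the clusters $S$ and $S'$ of two given vertices at level $p-\eta$. Suppose they are distinct and both have size at least $n^{1/3}$. At level $p$, their boundary edges are open with probability at least $\eta$, and edges disjoint from them are open with probability at least $p_2$, all independently.

By Jensen's inequality, multiplying the weights of all edges at one side of a pair by $\beta\le1$ leaves $F$ at least $\beta$ times its former value. Apply this at $S$ and then at $S'$, and use Proposition 6.1 at $p_2$ with $B_0=S'$. We find that $S$ and $S'$ remain apart with probability at most $\exp(\beta^2(1-cn^{\gamma/3}))$, where $\beta=\beta(\eta,p_2)>0$. A union bound shows that, with probability $1-o(1)$, all clusters of size at least $n^{1/3}$ at level $p-\eta$ lie in a single cluster at level $p$.

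Let $N_t(p)$ count the vertices in clusters of size at least $t$, and put $\theta_t(p)=\mathbb EN_t(p)/n$. With probability $1-o(1)$, at level $p$,
$$N_{n^{1/3}}(p-\eta)\le L_1\le L_1+L_2\le N_t(p)+2t .$$
For fixed $t$, the function $\theta_t$ is Lipschitz uniformly in $n$, and $\operatorname{Var}N_t(p)=O(n)$. Using (12), and letting $\eta\to0$ after $n\to\infty$, we obtain
$$\mathbb E_p|L_1/n-\theta_t(p)|+\mathbb E_pL_2/n\le2\zeta_t+o(1)\qquad(p\ge p_1).\tag{13}$$
Together with (12), this proves the assertions about $L_1$ and $L_2$.

Finally, let $p_1\le p<p+\varepsilon\le1$ and $t\ge2$. If $|C(v)|>dt$, some neighbour of $v$ has a cluster of size at least $t$ in $G_n-v$. The latter event is independent of the edges at $v$. Given it, $v$ is isolated at level $p$ and joined to that neighbour at level $p+\varepsilon$ with probability at least $\varepsilon(1-p)^{d-1}\ge\varepsilon^d$. Hence
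$$\theta_t(p+\varepsilon)-\theta_t(p)\ge c_1\varepsilon^d-o(1).$$
By (13), the same lower bound holds for the increment of $\mathbb EL_1/n$. Concentration forces $\mathbb EL_1/n\to c$ at $p_n^*(c)$, and sharpness follows. ∎

When the graphs have a common local structure, the density of the giant can be identified at every $p$, including near the critical point. For expanders, the location of the threshold was found by Alon, Benjamini and Stacey (2004) and Benjamini, Nachmias and Peres (2011).

**Corollary 6.3.** *Let $H$ be an infinite transitive graph with percolation probability $\theta_H$. Let $G_n$ be $(\alpha,\kappa,d)$-graphs with $n$ vertices. Suppose that, for each $R$ and all large $n$, every rooted ball of radius $R$ in $G_n$ is isomorphic to that of $H$. Then*
$$\sup_{p\in[0,1]}\mathbb E_p\big[\,|L_1/n-\theta_H(p)|+L_2/n\,\big]\longrightarrow0 .$$

*Proof.* Every finite subset of $H$ appears in $G_n$ with the same boundary, so $H$ is an $(\alpha,\kappa,d)$-graph. By Theorem 1.2 and the right continuity of $\theta_H$, we can choose $p_0<1$ with $\theta_H(p_0)$ positive and as small as we wish. Then (2) holds.

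For large $n$, $\theta_t(p)$ equals the probability that a cluster in $H$ has size at least $t$. By Theorem 1.3, this tends to $\theta_H(p)$ uniformly on $[p_0,1]$ as $t\to\infty$. So (13) handles $p\ge p_0$. For $p\le p_0$, use $\mathbb E_p(L_1+L_2)/n\le\theta_t(p_0)+2t/n$. ∎

Some hypothesis such as (2) is necessary.

**Proposition 6.4.** *For every $\alpha<1$ there are $0<p'<p''<1$ and a sequence of $(\alpha,\kappa,d)$-graphs, with sizes $n\to\infty$, for which $\mathbb P_p(L_1\ge0.6n)$ stays bounded away from $0$ and $1$ on $[p',p'']$.*

*Proof.* Let $X_N$, for large even $N$, be $3$-regular expanders with a common constant. By Proposition 3.1 of Benjamini et al. (2012), there is $p'<1$ at which $X_N$ has a component of size at least $0.9N$ with probability $1-o(1)$. By averaging, some vertex $u$ lies in it with probability at least $1/2$. Fix $p''\in(p',1)$ and an integer $j$ with $5(p'')^j\le1/2$.

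Let $M\sim N/\log^2N$ be even. Form the product of $X_M$ with a path of $\lceil\log_2N\rceil$ edges, and subdivide each of its edges into $j$ edges. Join each of the two end copies of $X_M$ to its own copy of $X_N$ by a matching of size $M$. Finally, join the two copies of $u$ by one extra edge. The graph has $n=(2+o(1))N$ vertices and bounded degrees.

Before subdivision, the graph is a chain of expanders linked by matchings of size $M$. Given a set $A$, call a vertex exceptional if it is in the minority of its expander with respect to membership in $A$, breaking ties arbitrarily. The boundary of $A$ is at least a constant times the number of exceptional vertices. If there are fewer than $M/4$ of them, either all expanders have the same majority or some matching has at least $M/2$ edges in $\partial A$. Thus $|\partial A|\ge c\min(|A|,|A^c|,M)$. Subdivision only changes the constant. Since $M\ge n^\alpha$ for large $N$, the required isoperimetric inequality holds.

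For $p\le p''$, counting paths shows that the subdivided product is crossed with probability at most $2M/N=o(1)$. If it is not crossed, $L_1\ge0.6n$ requires the extra edge to be open. Conversely, $L_1\ge0.6n$ holds if that edge is open and both copies of $u$ lie in components of size at least $0.9N$ of their own expanders. The probability in question therefore lies between $p'/4$ and $p''+o(1)$. ∎

The estimates in Theorem 1.3 are unlikely to be optimal. One expects both exponents to be of surface order, that is, $|S|^\alpha$ and $t^\alpha$, as Diskin et al. (2026) show for supercritical percolation on transitive graphs. Our proof also makes $k$ very large in terms of $r$, so it gives no power law at criticality. Finally, the proof of (3) uses the fact that opening an edge attaches one vertex at a time. It does not cover site percolation.

## References

Alon, N., Benjamini, I. and Stacey, A. (2004). Percolation on finite graphs and isoperimetric inequalities. *Ann. Probab.* **32** 1727–1745.

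Benjamini, I., Boucheron, S., Lugosi, G. and Rossignol, R. (2012). Sharp threshold for percolation on expanders. *Ann. Probab.* **40** 130–145.

Benjamini, I., Nachmias, A. and Peres, Y. (2011). Is the critical percolation probability local? *Probab. Theory Related Fields* **149** 261–269.

Benjamini, I. and Schramm, O. (1996). Percolation beyond $\mathbb Z^d$, many questions and a few answers. *Electron. Commun. Probab.* **1** 71–82.

van den Berg, J., Häggström, O. and Kahn, J. (2006). Some conditional correlation inequalities for percolation and related processes. *Random Structures Algorithms* **29** 417–435.

Blanc-Renaudie, A. (2026). Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.

Diskin, S., Easo, P., Radhakrishnan, R. R., Sudakov, B. and Tassion, V. (2026). Supercritical sharpness of percolation. arXiv:2603.03257.

Easo, P. (2024). Sharpness and locality for percolation on finite transitive graphs. arXiv:2408.12039.

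Easo, P. and Hutchcroft, T. (2023). The critical percolation probability is local. Preprint.

Gladkov, N. (2024). Percolation inequalities and decision trees. arXiv:2408.08457.

Gouéré, J.-B. (2026). On the proof of the Kozma–Nitzan conjecture. arXiv:2610.30063.

Grimmett, G. and Marstrand, J. (1990). The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London Ser. A* **430** 439–457.

Hartarsky, I., Severo, F. and Teixeira, A. (2026). Weighted isoperimetry implies percolation. arXiv:2609.07768.

Hayden, P., Headrick, M. and Maloney, A. (2013). Holographic mutual information is monogamous. *Phys. Rev. D* **87** 046003.

Hutchcroft, T. (2016). Critical percolation on any quasi-transitive graph of exponential growth has no infinite clusters. *C. R. Math. Acad. Sci. Paris* **354** 944–947.

Kozma, G. and Nitzan, S. (2024). A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.

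Leder, J. (2026). $\theta(p_c)=0$ for Bernoulli bond percolation on $\mathbb Z^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib. github.com/anthropics/formal-math.

Littlestone, N. and Warmuth, M. (1986). Relating data compression and learnability. Technical report, Univ. California, Santa Cruz.

Lyons, R. (1990). Random walks and percolation on trees. *Ann. Probab.* **18** 931–958.

Lyons, R. and Peres, Y. (2016). *Probability on Trees and Networks.* Cambridge Univ. Press.

O'Donnell, R. and Servedio, R. (2007). Learning monotone decision trees in polynomial time. *SIAM J. Comput.* **37** 827–844.

OpenAI (2026a). Critical bond and site percolation on the cubic lattice. Preprint, github.com/openai/math.

OpenAI (2026b). No percolation at criticality on quasi-transitive graphs. Preprint, github.com/openai/math.

Schonmann, R. H. (1999). Stability of infinite clusters in supercritical percolation. *Probab. Theory Related Fields* **113** 287–300.
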